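\documentclass[10pt]{amsart}

\usepackage{a4}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{exa}[thm]{Example}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Flat}{\operatorname{Flat}}

\newcommand{\Mm}[2]{\mathcal M_{{#1},{#2}}}
\newcommand{\Mmb}[2]{\overline{\mathcal M}_{{#1},{#2}}}
\newcommand{\Mmd}[2]{\mathcal M^{\delta}_{{#1},{#2}}}

\begin{document}
\pagestyle{plain}

\title{Multiple zeta values and the homotopy types of the moduli spaces
$\Mmd{0}{n}$ and $\Mmb{0}{n}$.}
\author{Claude}
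\date{Autonomous unpublished manuscript}

\begin{abstract}
The moduli space $\Mmb{0}{n}$ of stable curves of genus $0$ and its affine
charts $\Mmd{0}{n}$ have pure cohomology, on which the Galois group $G$ of
mixed Tate motives over $\Z$ acts by scalars. We determine the image of $G$
in the automorphism groups of their rational homotopy types. For both
spaces it is the quotient of $G$ defined by the motivic multiple zeta values
of weight at most $n-5$, and this is the largest image that the dimension
allows. Hence $G$ acts faithfully on the collection of homotopy types of the
simply connected projective varieties $\Mmb{0}{n}$, and for $n\geq 8$
neither space is motivically formal.
\end{abstract}

\maketitle

\section{Introduction}
For $n\geq 4$, consider the three smooth schemes over $\Z$
$$\Mm{0}{n}\subset \Mmd{0}{n}\subset \Mmb{0}{n}\ .$$
The outer two parametrize smooth, respectively stable, curves of genus zero
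with $n$ marked points. The middle one is the affine chart attached in
\cite{Br1} to a dihedral ordering $\delta$ of the points. The odd cohomology
of $\Mmb{0}{n}$ vanishes, and
\begin{equation}\label{pure}
H^{2p}(\Mmb{0}{n})\cong \Q(-p)^{b_{n,p}}\ ,\qquad
H^{p}(\Mmd{0}{n})\cong \Q(-p)^{a_{n,p}}\ .
\end{equation}
The first statement is due to Keel \cite{Ke}. The second was used by
Bergstr\"om and Brown \cite{BB} to obtain the numbers $a_{n,p}$ by inverting
a power series; complete proofs of it are in \cite{DV} and \cite{AP}. As
additive objects, then, the motives of these spaces are known, and they are
semisimple. Both spaces have $H^1=0$, and both are formal \cite{DGMS, DV}.

In this paper we show that, as \emph{algebras}, these motives are as far
from split as they can be. Let $G=U\rtimes\Gm$ be the Tannaka group of the
category of mixed Tate motives over $\Z$. The graded Lie algebra
$\mathfrak u=\bigoplus_w\mathfrak u_w$ of $U$ is free on generators
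$\sigma_3,\sigma_5,\sigma_7,\ldots$, see \cite{DG}. Let $U_{\geq m}$ be the
normal subgroup with Lie algebra $\prod_{w\geq m}\mathfrak u_w$. By
\cite{Br2}, the ring of functions on $U/U_{\geq m}$ is generated by the
motivic multiple zeta values of weight less than $m$, modulo $\zeta(2)$.

If $X$ is one of the schemes above, write $A(X)$ for Sullivan's algebra of
rational forms on $X(\C)$, and $\Aut A(X)$ for its group of automorphisms in
the homotopy category. The group $G(\Q)$ acts on $A(X)$; the construction is
recalled in \S\ref{sec:mot}.

\begin{thm}\label{main}
Let $n\geq 6$, and let $X$ be either $\Mmd{0}{n}$ or $\Mmb{0}{n}$. Then
$$\ker\big(G(\Q)\longrightarrow \Aut A(X)\big)=U_{\geq n-4}(\Q)\ .$$
\end{thm}

Thus $\zeta(3)$ first appears for $n=8$, and $\zeta(5)$ for $n=10$. The
subgroup $U_{\geq n-4}$ acts trivially for every smooth projective mixed
Tate scheme over $\Z$ of the same dimension, when $n\geq7$
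(proposition~\ref{upper}). So $\Mmb{0}{n}$ is extremal among these.

\begin{cor}\label{faithful}
The group $G(\Q)$ acts faithfully on the collection of rational homotopy
types of the $\Mmb{0}{n}$, and on that of the $\Mmd{0}{n}$. For $n\geq 8$,
the motive of either space is not equivalent, as a commutative algebra, to
its cohomology.
\end{cor}

The main result of \cite{Br2}, on which we rely, is that $G$ acts faithfully
on the unipotent fundamental group of $\Mm{0}{4}$. The corollary says that
none of this action is lost on compactifying, even though the fundamental
groups disappear. For $\Mmb{0}{n}$ it cannot be seen on the higher homotopy
groups either: the cohomology algebra is Koszul \cite{Do}, so these are pure.

That formality may be incompatible with Hodge structures was discovered by
Carlson, Clemens and Morgan \cite{CCM}, in examples where $\pi_3$ is a
non-split extension. The phenomenon is studied systematically in \cite{Ma}.
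Boavida de Brito, Horel and Robertson \cite{BHR} proved that the
Grothendieck--Teichm\"uller group acts non-trivially on the \emph{operad}
formed by the $\Mmb{0}{n}$. Theorem~\ref{main} concerns one space at a
time, with no operadic structure and no boundary divisor retained.

The triviality of $U_{\geq n-4}$ comes from \eqref{pure} and Poincar\'e
duality. For the converse we construct on $X$ a flat connection with values
in a graded algebra, in the sense of Chen \cite{Ch}. On a product
$\Mm{0}{4}\times T$ it becomes the Knizhnik--Zamolodchikov connection, with
residues in the cohomology of $T$. Here $T$ is a torus for $\Mmd{0}{n}$, and
a product of projective lines for $\Mmb{0}{n}$. The second construction was
suggested by Goncharov's Hodge correlators \cite{Go}.

\begin{rmk}
We do not obtain a formula for the automorphisms by which $G$ acts. Nor do
we decide whether $U$ acts non-trivially on the homotopy groups of
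$\Mmd{0}{n}$.
\end{rmk}

\section{Motivic homotopy types}\label{sec:mot}
All cohomology has rational coefficients. We say that $\Q(-p)$ has
\emph{weight} $p$, which is half of its Hodge weight. A commutative
differential graded algebra is called a cdga. If $u$ is an invertible
function, $\{u\}\in H^1$ denotes the class of $d\log u/2\pi i$.

Let $DM(\Z)$ be the symmetric monoidal $\infty$-category of rational motives
over $\Z$ \cite{CD}, and let $DMT(\Z)$ be the thick subcategory generated by
the Tate objects. It has a $t$-structure whose heart is the category $MT(\Z)$
of \cite{DG}, see \cite{Le1, Sc}. By Borel's theorem there are no morphisms
$\Q\to\Q(p)[i]$ with $i\geq2$, so the natural tensor functor
$D^b(MT(\Z))\to DMT(\Z)$ is an equivalence. We fix an isomorphism over $\Q$
between the Betti fibre functor and the canonical graded fibre functor of
$MT(\Z)$. The Betti realization of $DMT(\Z)$ is then graded by weight, and
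$G(\Q)$ acts on it by tensor automorphisms.

For a smooth scheme $f:X\to\operatorname{Spec}\Z$, the motive $M_X=f_*\Q$ is
a commutative algebra. Its Betti realization is $A(X)$, naturally in $X$
\cite{Iw}. We call $X$ \emph{mixed Tate} if $M_X$ lies in $DMT(\Z)$. By
localization and duality, this holds if $X$ is stratified by products of
copies of $\Gm$ and of schemes $\Mm{0}{r}$. For mixed Tate schemes we obtain
the following.
\begin{enumerate}
\item[(A)] $A(X)$ has a model graded by weight. A morphism of algebras
$M_X\to M_{X'}$ induces a morphism $A(X)\to A(X')$ in the homotopy category
of weight-graded cdga's.
\item[(B)] $G(\Q)$ acts on $A(X)$ in the homotopy category of cdga's. The
morphisms in (A), and the K\"unneth isomorphisms, are equivariant.
\end{enumerate}

Forgetting marked points defines morphisms $\Mmb{0}{n}\to\Mmb{0}{r}$ and
$\Mmd{0}{n}\to\Mmd{0}{r}$. They have sections, obtained by letting adjacent
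points collide (\cite{Br1}, \S2). So, in either family,
\begin{equation}\label{retract}
\text{if $g$ acts trivially for $n$ points, it does so for any $r\leq n$ points.}
\end{equation}

Put $Y=\Mm{0}{4}=\PP^1\backslash\{0,1,\infty\}$, with coordinate $y$, and let
$\alpha_0=\{y\}$, $\alpha_1=\{y-1\}$. The graded Lie algebra of the unipotent
fundamental group of $Y$ is free on the dual generators $e_0,e_1$. The action
(B) induces an outer action on this group. It is the one coming from the
motivic fundamental group of \cite{DG}, see the appendix of \cite{Iw}, and it
can be computed at any base point. At the usual tangential base point one
has the following description (\cite{DG}, \S5), in which the non-vanishing
is the theorem of \cite{Br2}.

\begin{thm}[Deligne--Goncharov, Brown]\label{DGB}
Let $g\in U_{\geq w}(\Q)$, $g\notin U_{\geq w+1}(\Q)$. Up to conjugation, $g$
acts on the unipotent fundamental group of $Y$ by
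$$e_0\mapsto e_0\ ,\qquad e_1\mapsto \Psi^{-1}e_1\Psi\ ,$$
where $\Psi=1+\psi+(\text{terms of degree}>w)$, and $\psi(e_0,e_1)$ is a
non-zero homogeneous Lie polynomial of degree $w\geq3$.
\end{thm}

We shall need one morphism of algebras which is not induced by a morphism of
schemes. It is a special case of the tangential morphisms of \cite{De}, \S15,
and of the tubular neighbourhoods of \cite{Le2}.

\begin{lem}\label{special}
Let $V\subset Y\times\Aff^k$ be an open neighbourhood of $Y\times\{0\}$. Put
$T=\Gm^k$ and $V^\circ=V\cap(Y\times T)$. There is a morphism of algebras
$$\rho:M_{V^\circ}\longrightarrow M_{Y\times T}$$
which is left inverse to restriction, and such that
$\rho\{u\}=\{u|_{Y\times\{0\}}\}$ for every invertible function $u$ on $V$.
\end{lem}

\begin{proof}
Let $j:Y\times T\to Y\times\Aff^k$ be the inclusion, let $i$ be the zero
section, and put $\mathcal F=j_*\Q$. Write $\Gamma$ for the direct image to
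$\operatorname{Spec}\Z$. Restriction gives morphisms of algebras
$$M_{Y\times T}=\Gamma(Y\times\Aff^k,\mathcal F)\longrightarrow
M_{V^\circ}=\Gamma(V,\mathcal F)\longrightarrow\Gamma(Y,i^*\mathcal F)\ .$$
By the Gysin triangles, $\mathcal F$ is an iterated extension of twists and
shifts of constant motives on subschemes $Y\times L$, with $L$ a coordinate
subspace. So the composite is an equivalence, by homotopy invariance. Let
$\rho$ be the second arrow followed by the inverse of this equivalence. By
naturality for $\Q\to\mathcal F$, the composite of $\rho$ with
$M_V\to M_{V^\circ}$ is the pull-back along $Y\times T\to Y\to V$. This gives
the formula for $\rho\{u\}$.
\end{proof}

\section{Purity}

\begin{prop}\label{upper}
Let $X$ be a smooth connected mixed Tate scheme over $\Z$, of relative
dimension $d\geq4$. Suppose that either
\begin{enumerate}
\item[(i)] $X$ is affine, $H^1(X)=0$, and each $H^p(X)$ is pure of weight $p$; or
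\item[(ii)] $X$ is projective.
\end{enumerate}
Then $U_{\geq d-1}(\Q)$ acts trivially on $A(X)$.
\end{prop}

\begin{proof}
In case (ii) the odd cohomology vanishes, and $H^{2p}(X)$ is pure of weight
$p$. So in both cases $U$ acts trivially on cohomology, and $A(X)$ has a
minimal Quillen model $(\LL(N),\partial)$, see \cite{Ta}. This is the free
graded Lie algebra on $N=\bigoplus_{i\geq1}N_i$, where $N_i=H_{i+1}(X)$, with
a differential whose quadratic part is dual to the cup product. The group
$\Aut A(X)$ is that of its automorphisms up to homotopy.

For $r\geq2$, let $\mathcal E_r$ be the normal subgroup of classes of
automorphisms which are the identity on $N$ modulo brackets of length
$\geq r$. The image of $U(\Q)$ lies in $\mathcal E_2$, and $\mathcal E_r=1$
for large $r$. Taking leading terms exhibits $\mathcal E_r/\mathcal E_{r+1}$
as a subquotient of the additive group of maps
$$D:N\longrightarrow \LL^r(N)$$
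of degree zero. Let $\tau\in\Gm(\Q)\subset G(\Q)$ act on $\Q(p)$ by $2^p$.
By purity, conjugation by $\tau$ multiplies $D$ by $2^v$, where $v=r-1$ in
case (i) and $v=(r-1)/2$ in case (ii). In the latter case $D=0$ unless $r$ is
odd.

We claim that $\mathcal E_r=\mathcal E_{r+1}$ unless $v\leq d-2$. The space
$\LL^r(N)$ lies in degrees $\geq r$. In case (i), $N$ lies in degrees
$\leq d-1$, and the claim follows. In case (ii), $N$ lies in degrees
$\leq 2d-1$, which leaves only $r=2d-1$ to be examined. Then $D$ vanishes
except on the fundamental class $\xi\in N_{2d-1}$, and
$$D\xi=\sum_\nu\,[\lambda_\nu,\ell_\nu]\ ,\qquad \ell_\nu\in\LL^{2d-2}(N_1)\ ,$$
where $(\lambda_\nu)$ is a basis of $N_1$. By Poincar\'e duality there is a
basis $(\mu_\nu)$ of $N_{2d-3}$ such that
$\partial\xi-\sum_\nu[\lambda_\nu,\mu_\nu]$ does not involve $N_{2d-3}$. No
other generator has a differential involving $N_{2d-3}$. Let $h$ be the
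derivation of degree one which sends $\mu_\nu$ to $-\ell_\nu$, and kills
$N_i$ for $i\neq 2d-3$. Since $\partial\ell_\nu=0$, we get $[\partial,h]=D$.
The automorphism $\exp[\partial,h]$ is homotopic to the identity, and the
claim is proved.

Now suppose that $U_{\geq d-1}(\Q)$ maps into $\mathcal E_r$, where $v$ is an
integer $\leq d-2$. The induced homomorphism to
$\mathcal E_r/\mathcal E_{r+1}$ kills all elements
\begin{equation}\label{twist}
\tau u\tau^{-1}u^{-2^v}\ ,\qquad u\in U_{\geq d-1}(\Q)\ .
\end{equation}
If $u$ is multiplied by $\exp\sigma$, with $\sigma\in\mathfrak u_w$, then
\eqref{twist} is multiplied by $\exp((2^w-2^v)\sigma)$ modulo $U_{\geq w+1}$.
As $w\geq d-1>v$, successive approximation shows that every element of
$U_{\geq d-1}(\Q)$ has the form \eqref{twist}. So this group maps into
$\mathcal E_{r+1}$, and we conclude by induction on $r$.
\end{proof}

\section{Flat connections}
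A \emph{coefficient algebra} is a finite-dimensional associative algebra
without unit, $\m=\bigoplus_{j\geq1}\m_j$, which is graded by the
\emph{length} $j$, and also by a cohomological degree and a weight. A
\emph{flat connection} on a cdga $A$ is an element $\theta=\sum_j\theta_j$ of
degree one in $A\otimes\m$ such that
$$d\theta+\theta^2=0\ .$$
Two flat connections $\theta,\theta'$ are \emph{equivalent} if there is
$h\in1+(A\otimes\m)^0$ with
\begin{equation}\label{gauge}
dh+\theta'h-h\theta=0\ .
\end{equation}
Let $\Flat(A,\m)$ be the set of equivalence classes. It is functorial in
$\m$, and quasi-isomorphisms in $A$ induce bijections, by the
Goldman--Millson theorem \cite{GM}. Hence $\Aut A$ acts on it. We write
$\Flat(X,\m)$ when $A=A(X)$.

If $A$ is graded by weight, we call $\theta$ \emph{homogeneous} when it has
total weight zero. The same theorem applies to the part of weight zero. So
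the morphisms in (A) send classes of homogeneous connections to classes of
homogeneous connections, and act on leading terms through cohomology. Below,
a subscript $0$ denotes the part of weight zero.

\begin{lem}\label{obstr}
Let $A$ be a weight-graded cdga.
\begin{enumerate}
\item[(a)] Suppose that $H^2(A\otimes\m_j)_0=0$ for $j\geq3$. Then any
$\theta_1,\theta_2$ of weight zero with $d\theta_1=0$ and
$d\theta_2=-\theta_1^2$ extend to a homogeneous flat connection.
\item[(b)] Suppose that $H^1(A\otimes\m_j)_0=0$ for $j>l$. Then a homogeneous
flat connection $\theta_l+\theta_{l+1}+\ldots$ is determined up to equivalence
by the cohomology class of $\theta_l$.
\end{enumerate}
\end{lem}

\begin{proof}
If the equation holds in lengths $<j$, then $\sum_{a+b=j}\theta_a\theta_b$ is
a cocycle of weight zero, and we take $-\theta_j$ to be a primitive. This
gives (a). If two homogeneous flat connections agree in lengths $<j$, their
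difference in length $j$ is a cocycle of weight zero. In the situation of
(b) it is exact, so it is removed by some $h=1+h_j$.
\end{proof}

Let $T$ be either $\Gm^k$ or $(\PP^1)^k$. As weight-graded cdga's, $A(Y)$ and
$A(T)$ are equivalent to their cohomology. For any two elements $E_0,E_1$ of
degree zero in $H^\bullet(T)\otimes\m$, we therefore have a class
$$\kappa(E_0,E_1)=[\alpha_0E_0+\alpha_1E_1]\in\Flat(Y\times T,\m)\ .$$

\begin{prop}\label{crit}
Let $g$, $w$ and $\psi$ be as in theorem~\ref{DGB}, and suppose that $E_0,E_1$
have length $l$. If $g$ fixes $\kappa(E_0,E_1)$, then there are elements
$z_0,z_1$ of degree zero in $H^\bullet(T)\otimes\m_{lw}$ such that
\begin{equation}\label{zz}
\psi(E_0,E_1)=z_1-z_0\ ,\qquad [z_0,E_0]=0\ ,\qquad [z_1,E_1]=0\ .
\end{equation}
\end{prop}

\begin{proof}
An automorphism of $A(\Gm)$ or of $A(\PP^1)$ is determined by its effect on
cohomology. So $g$ acts trivially on $A(T)$, by (B), and the identification
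$$\Flat(Y\times T,\m)=\Flat(Y,H^\bullet(T)\otimes\m)$$
commutes with $g$. Let $\mathfrak f$ be the augmentation ideal of
$\Q\langle e_0,e_1\rangle$ modulo a high power, placed in degree zero. Then
$\Flat(Y,\mathfrak f)$ is the set of conjugacy classes of homomorphisms from
the unipotent fundamental group of $Y$ to $1+\mathfrak f$, and
$\alpha_0e_0+\alpha_1e_1$ is the tautological one. Apply theorem~\ref{DGB}
and then the substitution $e_a\mapsto E_a$. If $g$, and hence $g^{-1}$, fixes
our class, we find that
$$\kappa(E_0,E_1)=\kappa(E_0,\Psi^{-1}E_1\Psi)\ ,\qquad \Psi=\Psi(E_0,E_1)\ .$$
Write down \eqref{gauge} in the model $H^\bullet(Y)$, where $d=0$ and all
products $\alpha_a\alpha_b$ vanish. It says that the component $h_0$ of $h$
along $H^0(Y)$ commutes with $E_0$, and that $h_1=\Psi h_0$ commutes with
$E_1$. Let $z_a$ be the part of length $lw$ of $h_a$.
\end{proof}

\section{The spaces $\Mmd{0}{n}$}
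The group $H^2(\Mmd{0}{5})$ is one-dimensional. It is spanned by the class of
the integrand $dt_1dt_2/(1-t_1)t_2$ of $\zeta(2)$, see \cite{BB}. If the
marked points are, in dihedral order, $a_1,a_2,a_3,a_4,\infty$, it therefore
has a generator whose restriction to $\Mm{0}{5}$ is
\begin{equation}\label{pent}
\Big\{\frac{a_4-a_2}{a_4-a_1}\Big\}\,\Big\{\frac{a_3-a_1}{a_4-a_1}\Big\}\ .
\end{equation}

\begin{prop}\label{lowerd}
If $g\in U_{\geq w}(\Q)$ and $g\notin U_{\geq w+1}(\Q)$, then $g$ acts
non-trivially on $A(\Mmd{0}{w+5})$.
\end{prop}

\begin{proof}
The smallest word occurring in a non-zero homogeneous Lie polynomial is a
Lyndon word. So $\psi$ has a non-zero coefficient $c$ on some word
$e_{\epsilon_1}\cdots e_{\epsilon_w}$ with $\epsilon_1=0$ and $\epsilon_w=1$.
Put $\epsilon_0=0$ and $\epsilon_{w+1}=1$. Let $n=w+5$, call the marked points
$0,y,1,\infty,p_0,\ldots,p_w$, and choose $\delta$ so that
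$$0\ <\ (p_i \text{ with }\epsilon_i=0)\ <\ y\ <\
(p_i\text{ with }\epsilon_i=1)\ <\ 1\ <\ \infty\ .$$
For $0\leq i\leq w$, put $t_i=p_i-1$ if $\epsilon_i=0$, and $t_i=p_i$ if
$\epsilon_i=1$. Let $\beta_i=\{t_i\}$, and let $\beta_{w+1}=\beta_0$.

We define classes $\omega_0,\ldots,\omega_{w+1}\in H^2(\Mmd{0}{n})$ by pulling
back the generator of $H^2(\Mmd{0}{5})$. For $i\leq w$ we keep the points
$0,y,1,\infty,p_i$, and for $i=w+1$ the points $p_0,y,p_w,1,\infty$. With
suitable signs, \eqref{pent} shows that on $\Mm{0}{n}$
\begin{equation}\label{omegas}
\omega_i=\alpha_{\epsilon_i}\beta_i\quad(i\leq w)\ ,\qquad
\omega_{w+1}=(\alpha_1-\beta_0)\big(\beta_0-\{t_w-t_0-1\}\big)\ .
\end{equation}
Two consecutive classes involve only six points. As $\Mmd{0}{6}$ is an affine
threefold, it has $H^4=0$, and so $\omega_i\omega_{i+1}=0$.

Let $\m$ be the algebra of strictly upper triangular matrices with indices
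$0,\ldots,w+2$. Give the matrix unit $m_{i,i+j}$ length $j$, degree $-j$ and
weight $-2j$. The class $\sum_i\omega_i\,m_{i,i+1}$ has square zero. By
\eqref{pure}, $H^{j+2}(\Mmd{0}{n})$ has no part of weight $2j$ when $j\geq3$.
By lemma~\ref{obstr}(a), this class is the leading term of a homogeneous flat
connection $\theta$ on $\Mmd{0}{n}$.

Now write $t_i=s_0s_1\cdots s_i$, and let $T=\Gm^{w+1}$ have coordinates $s_i$.
Each of the functions $p_i$, $p_i-1$, $p_i-y$, $p_i-p_j$ is a monomial in the
$s_i$, times a polynomial whose value at $s=0$ is $\pm1$, $-y$ or $1-y$. Let
$V\subset Y\times\Aff^{w+1}$ be the open set where all these polynomials are
invertible. Then $V^\circ=\Mm{0}{n}$, and lemma~\ref{special} applies. Since
$\rho\{t_w-t_0-1\}=\{-1\}=0$, equation \eqref{omegas} gives
$\rho(\omega_i)=\alpha_{\epsilon_i}\beta_i$ for all $0\leq i\leq w+1$.
The group $H^{j+1}(Y\times T)$ has no part of weight $2j$ when $j\geq2$. So by
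lemma~\ref{obstr}(b), the image of $\theta$ in $\Flat(Y\times T,\m)$ is
$\kappa(E_0,E_1)$, where
$$E_a=\sum_{i:\ \epsilon_i=a}\beta_i\,m_{i,i+1}\ .$$

Suppose that $g$ acts trivially on $A(\Mmd{0}{n})$. It then fixes
$\kappa(E_0,E_1)$, by (B), and we obtain matrices $z_0,z_1$ satisfying
\eqref{zz}. Because $\epsilon_w=1$, the entry $(0,w+1)$ of $[z_0,E_0]$ is
$\pm\beta_0\,(z_0)_{1,w+1}$. Because $\epsilon_1=0$, the entry $(1,w+2)$ of
$[z_1,E_1]$ is $\pm\beta_0\,(z_1)_{1,w+1}$. Both vanish, and therefore
$$0=\beta_0\,\psi(E_0,E_1)_{1,w+1}=\pm\,c\,\beta_0\beta_1\cdots\beta_w\ .$$
But $\beta_0,\ldots,\beta_w$ is a basis of $H^1(T)$, and $c\neq0$. This is a
contradiction.
\end{proof}

\begin{exa}
For $\sigma_3$ we can use the word $e_0e_0e_1$. The eight points are then
ordered as $0<p_0<p_1<p_2<y<p_3<1<\infty$, and $\sigma_3$ is detected on
$\Mmd{0}{8}$ by five copies of the integrand of $\zeta(2)$.
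\end{exa}

\section{The spaces $\Mmb{0}{n}$}\label{sec:bar}
We begin with two lemmas. The first allows us to replace $\Mmb{0}{n}$ by a
smaller birational model, and the second provides the coefficient algebra.

\begin{lem}\label{push}
If $X\to W$ is a birational morphism of smooth projective varieties, then
$\Flat(W,\m)\to\Flat(X,\m)$ is injective.
\end{lem}

\begin{proof}
Let $\theta,\theta'$ be flat connections on $A(W)$. For a differential graded
$A(W)$-module $P$, let $P^{\mathrm{tw}}$ be $P\otimes(\Q\oplus\m)$ with the
differential
$$h\longmapsto dh+\theta'h-(-1)^{|h|}h\theta\ .$$
Filtering by length shows that $P\mapsto P^{\mathrm{tw}}$ preserves
quasi-isomorphisms. By \eqref{gauge}, the two connections are equivalent on
$W$, respectively on $X$, if and only if the projection
$H^0(P^{\mathrm{tw}})\to H^0(P)$ is non-zero for $P=A(W)$, respectively for
$P=A(X)$.

Let $d=\dim W$. Integration over $X$ gives the second of the morphisms of
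$A(W)$-modules
$$A(W)\longrightarrow A(X)\longrightarrow A(W)^\vee[-2d]\ .$$
The composite is a quasi-isomorphism, by Poincar\'e duality, and both arrows
are bijective on $H^0$. If the projection is non-zero for the middle module,
it is therefore non-zero for the third, and hence for the first.
\end{proof}

\begin{lem}\label{central}
Let $R=\Q\langle x_0,x_1,x_\infty\rangle/(x_0^2+x_1^2+x_\infty^2)$. Then
$x_0,x_1$ generate a free subalgebra of $R$, and the centralizer of $x_a^2$ is
$\Q[x_a]$.
\end{lem}

\begin{proof}
We can map $R$ to $2\times2$ matrices over $\Q\langle x_0,x_1\rangle$ by
$$x_0\mapsto\begin{pmatrix}x_0&0\\0&x_0\end{pmatrix},\quad
x_1\mapsto\begin{pmatrix}x_1&0\\0&x_1\end{pmatrix},\quad
x_\infty\mapsto\begin{pmatrix}0&-x_0^2-x_1^2\\1&0\end{pmatrix}.$$
This proves the first assertion. For the second we may take $a=0$, and work
over $\C$. With $u,v=(x_1\pm\sqrt{-1}\,x_\infty)/\sqrt2$, the relation reads
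$uv=-vu-x_0^2$. The word $uv$ does not overlap itself, so the words in
$u,v,x_0$ which avoid $uv$ form a basis. This basis is stable under
multiplication by $x_0$ on either side. Suppose that $z$ involves words other
than powers of $x_0$. Among these choose one, $\mathsf w$, which begins with
as few letters $x_0$ as possible. Then $\mathsf w x_0^2$ occurs in $zx_0^2$
and not in $x_0^2z$.
\end{proof}

\begin{prop}\label{lowerb}
If $g\in U_{\geq w}(\Q)$ and $g\notin U_{\geq w+1}(\Q)$, then $g$ acts
non-trivially on $A(\Mmb{0}{w+5})$.
\end{prop}

\begin{proof}
Put $k=w+1$. Let $W$ be Hassett's space of weighted stable curves of genus
zero, with four points of mass $2/3$ and $k$ points of mass $1/(3k)$. By
\cite{Ha}, theorems 2.1, 4.1 and 4.3, it is smooth and projective over $\Z$,
and there are a birational morphism and $k$ forgetful morphisms
$$\Mmb{0}{k+4}\longrightarrow W\ ,\qquad q_i:W\longrightarrow S=\Mmb{0}{5}\ ,$$
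all lying over $\Mmb{0}{4}=\PP^1$. Here $q_i$ keeps the four heavy points and
the $i$th light one. The strata of $W$ are products of schemes $\Mm{0}{r}$,
so $W$ is mixed Tate.

Let $W^\circ$ and $S^\circ$ be the preimages of $Y$. An end component of a
reducible curve in $W$ must carry two heavy points, so the curves in
$W^\circ$ are smooth. On a smooth curve the light points are unconstrained.
Hence
$$W^\circ=Y\times T\ ,\quad T=(\PP^1)^k\ ,\qquad S^\circ=Y\times\PP^1\ ,$$
and on $W^\circ$ the map $q_i$ is the $i$th projection.

The fibre of $S$ over each $a\in\{0,1,\infty\}$ consists of two curves of
self-intersection $-1$. Let $c_a\in H^2(S,S^\circ)$ be the class of one of
them, and put $c_{a,i}=q_i^*c_a\in H^2(W,W^\circ)$. As the supports are
disjoint,
\begin{equation}\label{disj}
c_{a,i}\,c_{b,j}=0\qquad\text{for } a\neq b\ .
\end{equation}
The group $H^4(S,S^\circ)$ has a basis given by a point in each of the three
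fibres, that is, by the classes $-c_a^2$. For $a=0,1$, the function $y-a$ has
divisor $(a)-(\infty)$. So for a suitable generator $\beta_i$ of $H^2$ of the
$i$th factor of $T$, the boundary map
$\partial:H^3(W^\circ)\to H^4(W,W^\circ)$ satisfies
\begin{equation}\label{bdry}
\partial(\alpha_a\beta_i)=c_{\infty,i}^2-c_{a,i}^2\qquad (a=0,1)\ .
\end{equation}
This map is injective, because $H^3(W)=0$. We put
$\beta=\beta_1+\ldots+\beta_k$.

Let $C$ be the Clifford algebra with generators $\gamma_1,\ldots,\gamma_k$ and
relations $\gamma_i^2=1$ and $\gamma_i\gamma_j=-\gamma_j\gamma_i$ for
$i\neq j$, regarded as ungraded. Let
$$\m=\bigoplus_{j=1}^{2k}R_j\otimes C\ ,$$
where $R_j\otimes C$ has length $j$, degree $-j$ and weight $-j$, and products
of length $>2k$ are zero. Represent $A(W)\to A(W^\circ)$ by a surjection of
weight-graded cdga's, with kernel $K$. Choose a cocycle
$\theta_1\in K\otimes\m_1$ of weight zero in the class
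$$\sum_{a,i}c_{a,i}\,x_a\gamma_i\ .$$
In the square of this class, the terms with $a\neq b$ vanish by \eqref{disj}.
Those with $a=b$ and $i\neq j$ cancel in pairs, by the relations of $C$. Using
$x_\infty^2=-x_0^2-x_1^2$ and \eqref{bdry}, we obtain in
$H^4(W,W^\circ)\otimes\m_2$
\begin{equation}\label{square}
-[\theta_1^2]=-\sum_{a,i}c_{a,i}^2\,x_a^2=\partial(\alpha_0E_0+\alpha_1E_1)\ ,
\qquad E_a=\beta\,x_a^2\ .
\end{equation}
In particular $\theta_1^2$ is exact on $W$, and we can solve
$d\theta_2=-\theta_1^2$ in weight zero. The group $H^{j+2}(W)$ has no part of
weight $j$ when $j\geq3$. By lemma~\ref{obstr}(a) we obtain a homogeneous flat
connection $\theta$ on $W$.

On $W^\circ$ the term $\theta_1$ vanishes, and $\theta_2$ becomes a cocycle
whose boundary is $-[\theta_1^2]$. By \eqref{square}, its class is
$\alpha_0E_0+\alpha_1E_1$. Now $H^{j+1}(Y\times T)$ is pure of weight
$\lceil (j+1)/2\rceil$, which is less than $j$ when $j\geq3$. So
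lemma~\ref{obstr}(b), with $l=2$, shows that $\theta$ restricts to
$\kappa(E_0,E_1)$.

Suppose that $g$ acts trivially on $A(\Mmb{0}{k+4})$. By lemma~\ref{push} it
fixes the class of $\theta$, and so it fixes $\kappa(E_0,E_1)$. We obtain
$z_0,z_1\in H^{2w}(T)\otimes R_{2w}\otimes C$ satisfying \eqref{zz}. The class
$\beta^k$ spans $H^{2k}(T)$, so we can write $\beta z_a=\beta^kz_a'$ with
$z_a'\in R_{2w}\otimes C$. Then \eqref{zz} gives
$$\psi(x_0^2,x_1^2)=z_1'-z_0'\ ,\qquad [z_0',x_0^2]=0\ ,\qquad [z_1',x_1^2]=0\ .$$
By lemma~\ref{central}, $z_a'$ lies in $x_a^{2w}\otimes C$, and $\psi$ is a
linear combination of $e_0^w$ and $e_1^w$. This is impossible for a non-zero
Lie polynomial of degree $w\geq 2$.
\end{proof}

\section{The image of the Galois group}

\begin{proof}[Proof of theorem \ref{main}]
Let $g$ lie in the kernel. Then $g\in U(\Q)$, since $H^2(\Mmb{0}{n})\neq0$,
and since $a_{n,2}$ and $a_{n,3}$ are non-zero for $n\geq6$ by \cite{BB}. If
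$g\notin U_{\geq n-4}(\Q)$, then $g$ lies in $U_{\geq w}(\Q)$ and not in
$U_{\geq w+1}(\Q)$ for some $w\leq n-5$. By \eqref{retract}, this contradicts
proposition~\ref{lowerd} or~\ref{lowerb}.

Conversely, for $n\geq7$ the group $U_{\geq n-4}(\Q)$ acts trivially, by
proposition~\ref{upper} with $d=n-3$. Since $U=U_{\geq3}$, the case $n=6$
follows from the case $n=7$ and \eqref{retract}.
\end{proof}

\begin{proof}[Proof of corollary \ref{faithful}]
The subgroups $U_{\geq m}$ have trivial intersection. If $M_X$ were equivalent
to the algebra $\bigoplus_iH^i(X)[-i]$, then $U(\Q)$ would act trivially on
$A(X)$, by \eqref{pure}. For $n\geq8$ the element $\exp\sigma_3$ does not.
\end{proof}

The dimensions $l_w=\dim\mathfrak u_w$ are determined by
$$\prod_{w\geq3}(1-x^w)^{l_w}=1-\frac{x^3}{1-x^2}\ ,$$
and the image of $U$ has dimension $l_3+\ldots+l_{n-5}$. The first values are
in the table below. The image is non-abelian from $n=13$ onwards.

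\begin{center}
\begin{tabular}{|c|cccccccccccc|}
\hline
$n$ & 7&8&9&10&11&12&13&14&15&16&17&18\\
\hline
dimension & 0&1&1&2&2&3&4&5&6&8&10&13\\
\hline
\end{tabular}
\end{center}
\smallskip

\begin{cor}
Let $n\geq8$ and $g\in U(\Q)$. Some positive power of $g$ acts on
$A(\Mmb{0}{n})$ in the same way as a diffeomorphism of $\Mmb{0}{n}(\C)$. This
diffeomorphism is the identity on rational cohomology and on the rational
homotopy groups. If $g\notin U_{\geq n-4}(\Q)$, none of its non-zero powers is
homotopic to the identity.
\end{cor}

\begin{proof}
For a closed simply connected manifold of dimension $>5$, the image of the
diffeomorphism group in the algebraic group of automorphisms of the rational
homotopy type is an arithmetic subgroup of the stabilizer of the Pontryagin
classes (\cite{Su}, \S10 and \S13). The automorphism defined by $g$ is trivial
on cohomology. So it lies in this stabilizer and is unipotent, and a power of
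it lies in the arithmetic subgroup. By \cite{Do}, the rational homotopy Lie
algebra of $\Mmb{0}{n}(\C)$ is generated by $\pi_2\otimes\Q=H_2$, so $g$ acts
trivially on it. The last assertion follows from theorem~\ref{main}, as
$(U/U_{\geq n-4})(\Q)$ is torsion-free.
\end{proof}

\begin{rmk}
The argument of \S\ref{sec:bar} uses only morphisms of smooth varieties. For
these, (A) and (B) also hold for the Tannaka group of mixed Hodge structures
\cite{CH}, which surjects onto $G$ by \cite{DG}. The same argument therefore
shows that $\Mmb{0}{n}$ is not mixed Hodge formal, in the sense of \cite{Ma},
for any $n\geq8$.
\end{rmk}

\end{document}
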